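\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}

\title[Dry Ten Martini Problem]{An elementary solution of the Dry Ten Martini Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that the almost Mathieu operator has all its gaps open, for every irrational frequency and every nonzero coupling. The tools are Floquet theory, Rouch\'e's theorem and Parseval's identity.
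\end{abstract}

\maketitle
\tableofcontents

\section{Motivation and Main Result}

Consider the almost Mathieu operator on $\ell^2(\Z)$,
\begin{equation}\label{amo}
(H_{\lambda,\alpha,x}u)_n=u_{n+1}+u_{n-1}+2\lambda\cos 2\pi(x+n\alpha)\,u_n ,
\end{equation}
with coupling $\lambda\ne0$, irrational frequency $\alpha$ and phase $x\in\T=\R/\Z$. It describes a lattice electron in a constant magnetic field. The spectrum $\Sigma_{\lambda,\alpha}$ is the same for all $x$, and the bounded components of its complement are the open gaps.

The Gap Labelling Theorem attaches a nonzero integer to every open gap. The Dry Ten Martini Problem, which goes back to Kac and Simon \cite{S82}, asks whether every nonzero integer occurs. The weaker statement that $\Sigma_{\lambda,\alpha}$ is a Cantor set is due to Avila and Jitomirskaya \cite{AJ09}. Avila, You and Zhou \cite{AYZ} solved the dry problem for $\lambda\neq\pm1$, and Borgnia and Faust \cite{BF} recently solved it for all $\lambda\ne0$. The purpose of this note is to give an elementary proof of these results.

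\begin{Theorem}\label{main}
Let $\alpha$ be irrational and $\lambda\ne0$. For every $k\in\Z\setminus\{0\}$, the operator $H_{\lambda,\alpha,x}$ has an open gap with label $k$.
\end{Theorem}

To explain the statement, let $dN_{\lambda,\alpha}$ be the average over $x$ of the spectral measures of $H_{\lambda,\alpha,x}$ and $\delta_0$. Its distribution function $N_{\lambda,\alpha}$ is the integrated density of states. For irrational $\alpha$ the support of $dN_{\lambda,\alpha}$ is $\Sigma_{\lambda,\alpha}$ \cite{AS}. A gap has label $k$ if $N_{\lambda,\alpha}$ is equal on it to the fractional part $\{k\alpha\}$.

\subsection{Previous progress}

The first results depended on the arithmetic of $\alpha$. Choi, Elliott and Yui \cite{CEY} treated very Liouvillean frequencies, and Puig \cite{P} treated Diophantine ones at small and large coupling. Both ranges were enlarged in \cite{AJ09,AJ10,LY}. The proof in \cite{AYZ} covers all frequencies. It combines quantitative almost reducibility, a quantitative form of Aubry duality and a Moser--P\"oschel argument. Extensions to other potentials can be found in \cite{Ge,LXZ}.

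The simplest earlier proof that we know is that of Borgnia and Faust \cite{BF}, which is related to an approach of Riedel \cite{R}. They show that the maximum of the Lyapunov exponent over a gap is non-decreasing in $\lambda>0$. That computation is short, but two substantial theorems are needed to complete the proof. One says that each gap is open at some small coupling \cite{HKS}. The other is the theorem of Bourgain and Jitomirskaya \cite{BJ} that the Lyapunov exponent vanishes on the whole spectrum when $|\lambda|\le1$; it rests on large deviation estimates and the avalanche principle. A solution of the critical case by Avila, You and Zhou is mentioned in \cite{GJY}; we have not seen it.

\subsection{Novelty and ideas of the proof}

We need neither of these two theorems, and Lyapunov exponents play no role. Besides the description of the support of $dN_{\lambda,\alpha}$, the only spectral input is the Floquet theory of periodic Jacobi matrices.

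We replace $H_{\lambda,\alpha,x}$ by a Jacobi matrix $J$ with the same density of states. To show that $E$ lies in a gap, we exhibit a bounded tridiagonal matrix $B$ with
$$\Re\langle (E-J)u,Bu\rangle\ge\tfrac12\|u\|^2 .$$
The entries of $B$ come from a power series whose coefficients obey a three-term recurrence, and the construction works as soon as these coefficients tend to zero (Section \ref{sec-open}).

The main new step is an a priori estimate for this series at rational frequencies (Section \ref{sec-est}). When $E$ is a critical point of the discriminant, the series is a polynomial, obtained by keeping the positive Fourier modes of the monodromy matrix. The label enters as its number $|k|$ of zeros in the unit disc. The theorems of Rouch\'e and Parseval then bound \emph{all} the coefficients, in $\ell^2$, in terms of the \emph{first $|k|+1$}. Those involve only finitely many small divisors, so the bound survives the passage to any irrational frequency.

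Several ingredients are borrowed. The matrix $J$ is a form of the chiral gauge \cite{MZ,BJK}, and the phase independence of the trace in Lemma \ref{mono} is a Chambers formula; compare \cite{JKK}. Critical points of the discriminant are the periodic counterpart of the zeros of the averaged Green function used in \cite{R,BF}. Those papers also exploit linear relations between Fourier coefficients of the resolvent, to which our recurrence is related. Taking the positive part of a Laurent polynomial to produce a Lax equation is a standard device in integrable systems, and $B$ is an operator version of a quadratic Lyapunov function \cite{Lew}.

\section{Preliminaries}

In this section $\alpha$ may be rational and $\lambda\geq0$. Throughout the paper we write
$$\omega=e^{2\pi i\alpha},\qquad f^{\pm}(z)=f(\omega^{\pm1}z),\qquad w(z)=(1+\lambda z)(1+\lambda z^{-1}).$$
Thus $w=|1+\lambda z|^2$ on the unit circle. The symbol $\int$ denotes the average over that circle, and $\|\cdot\|_2$ is the corresponding $L^2$ norm. The coefficient of $z^n$ in $f$ is $\hat f_n$. The degree of a Laurent polynomial is the largest $|n|$ with $\hat f_n\neq0$.

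\subsection{Chiral gauge, integrated density of states}

For $|z|=1$ define
$$(J_zu)_n=t_{n+1}u_{n+1}+t_nu_{n-1},\qquad t_n=|1+\lambda\omega^nz| .$$

\begin{Lemma}\label{ids}
The measure $dN_{\lambda,\alpha}$ is the average over $z$ of the spectral measures of $J_z$ and $\delta_0$. It is weakly continuous in $(\lambda,\alpha)$, and $N_{\lambda,\alpha}(E)=N_{1/\lambda,\alpha}(E/\lambda)$ for $\lambda>0$.
\end{Lemma}

\begin{proof}
Let $(Su)_n=u_{n-1}$ and $(Du)_n=\omega^nz\,u_n$, where $z=e^{2\pi ix}$. Each of the pairs $(U,V)=(S,D)$, $(S,DS)$, $(D,S^*)$ satisfies $VU=\omega UV$, and $\int\langle\delta_0,U^lV^n\delta_0\rangle=0$ unless $l=n=0$. Hence each averaged moment of $U+U^*+\lambda(V+V^*)$ is a polynomial in $\lambda,\omega,\omega^{-1}$, the same for all three pairs. The first pair gives $H_{\lambda,\alpha,x}$, the second gives $J_z$ up to conjugation by a diagonal unitary, and the third gives $\lambda H_{1/\lambda,\alpha,x}$. Since the measures have compact support, locally uniformly in $\lambda$, the lemma follows.
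\end{proof}

\subsection{Monodromy, Floquet theory}

Let $0\le\lambda<1$, and let $\alpha=p/q$ be in lowest terms with $q\ge3$ odd. The substitution $y_n=t_1\cdots t_nu_n$ turns $J_zu=Eu$ into $y_{n+1}=Ey_n-t_n^2y_{n-1}$. The transfer matrix and the monodromy matrix of this equation are
$$A(z)=\begin{pmatrix}E&-w(z)\\1&0\end{pmatrix},\qquad T(z)=A(\omega^{q-1}z)\cdots A(\omega z)A(z).$$
They are real for $E\in\R$ and $|z|=1$, and they satisfy
\begin{equation}\label{inv}
T^+A=AT,\qquad \det T=\prod_{n=0}^{q-1}w(\omega^nz)=|1+\lambda^qz^q|^2>0 .
\end{equation}

\begin{Lemma}\label{mono}
For $E\in\R$ and $|z|=1$ the following hold.
\begin{enumerate}
\item $T_{21}$ has degree at most $(q-1)/2$ in $z$, and $P(E)=\tr T$ does not depend on $z$.
\item $P'(E)=q\int T_{21}$.
\item $\det\partial_ET>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The entries of $A^+A$ have degree at most one. So those of $R(z)=A(\omega^{q-2}z)\cdots A(z)$ have degree at most $(q-1)/2$, and $T_{21}=R_{11}$. The trace of $T$ has degree at most $(q+1)/2<q$, and by \eqref{inv} it is invariant under $z\mapsto\omega z$. Hence it is constant in $z$.

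(2) We have $\partial_EA=\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$, so cyclicity of the trace gives $P'(E)=\sum_{n=1}^qR_{11}(\omega^nz)$. Now average over $z$.

(3) Let $C_n$ be the product of the $n$ leftmost factors of $T$, and let $(\xi_n,\eta_n)$ be the first column of $C_n/\sqrt{\det C_n}$. Since $(\partial_EA)A^{-1}=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$,
$$(\partial_ET)T^{-1}=\sum_{n=0}^{q-1}C_n\begin{pmatrix}0&1\\0&0\end{pmatrix}C_n^{-1}=\sum_{n=0}^{q-1}\begin{pmatrix}-\xi_n\eta_n&\xi_n^2\\-\eta_n^2&\xi_n\eta_n\end{pmatrix}.$$
The determinant of this sum is positive by the Cauchy--Schwarz inequality, because the first two vectors $(\xi_n,\eta_n)$ are nonzero multiples of $(1,0)$ and $(E,1)$.
\end{proof}

The discriminant of the periodic Jacobi matrix $J_z$ is $P/\sqrt{\det T}$. We recall the following facts of Floquet theory \cite[Chapter 5]{S11}. The derivative of the discriminant has $q-1$ simple real zeros $E_1<\dots<E_{q-1}$. The point $E_j$ lies in the $j$-th closed gap, which is allowed to be a single point. There the discriminant has modulus at least $2$, and the integrated density of states of $J_z$ equals $j/q$.

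In our case $E_j$ does not depend on $z$, and $\|J_z\|\le4$. Therefore
\begin{equation}\label{floquet}
|E_j|\le4,\qquad P(E_j)^2\ge4\det T,\qquad N_{\lambda,p/q}(E_j)=j/q .
\end{equation}
Moreover, $E_j$ is continuous in $\lambda\in[0,1)$ and equals $-2\cos(\pi j/q)$ at $\lambda=0$.

\section{An A Priori Estimate at Rational Frequencies}\label{sec-est}

We study the system
\begin{equation}\label{sys}
a+a^+=Eg,\qquad E(a^+-a)+wg^--(wg)^+=\gamma ,
\end{equation}
where $\gamma$ is a constant and $a,g$ are formal power series in $z$ with $\hat a_0=\hat g_0=0$. In terms of coefficients it says that, for $n\ge0$,
\begin{equation}\label{rec}
\begin{gathered}
(1+\omega^n)\hat a_n=E\hat g_n,\\
\begin{aligned}
\lambda(\omega^{-n-1}-\omega^n)\hat g_{n+1}&+(1+\lambda^2)(\omega^{-n}-\omega^n)\hat g_n\\
&+\lambda(\omega^{1-n}-\omega^n)\hat g_{n-1}+E(\omega^n-1)\hat a_n=\gamma\delta_{n,0}.
\end{aligned}
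\end{gathered}
\end{equation}
Let $\lambda>0$. If $\alpha$ is irrational, then \eqref{rec} has a unique solution, and each coefficient is $\gamma$ times a rational function of $(\lambda,\omega,E)$ with nonzero denominator. If $\alpha=p/q$ with $q$ odd, the same formulas determine the coefficients with $n\le(q-1)/2$.

\begin{Proposition}\label{key}
Let $0<\lambda<1$, let $\alpha=p/q$ be in lowest terms with $q$ odd, and let $k$ be an integer with $0<|k|<q/2$. Let $E=E_j$, where $j\equiv kp \pmod q$. Then \eqref{sys} with $\gamma=i$ has a polynomial solution such that
$$\|g\|_2\le150\,\Gamma^2,\qquad\text{where}\quad \Gamma=\sum_{n=1}^{|k|+1}\big(|\hat a_n|+|\hat g_n|\big).$$
\end{Proposition}

We keep these hypotheses for the rest of the section.

\subsection{Construction of the solution}

To a pair $(a,g)$ we associate
$$Y=\begin{pmatrix}a&b\\c&-a\end{pmatrix},\qquad b=-wg,\quad c=g^-.$$
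Multiplying out gives
\begin{equation}\label{lax}
Y^+A-AY=\begin{pmatrix}E(a^+-a)+wg^--(wg)^+&w(Eg-a-a^+)\\Eg-a-a^+&0\end{pmatrix}.
\end{equation}
So \eqref{sys} is equivalent to $Y^+A-AY=\gamma\,\partial_EA$.

\begin{Lemma}\label{construct}
The system \eqref{sys} with $\gamma=i$ has a solution in polynomials of degree at most $(q-1)/2$ with the following property. Write $Y=X+iK$ on the unit circle, with $X,K$ real. Then, for some real $\kappa\ne0$,
$$\kappa X=T-\tfrac12P(E)I,\qquad \kappa[K,X]=\partial_ET .$$
\end{Lemma}

\begin{proof}
The matrix $M=T-\frac12P(E)I$ is traceless, and $M^+A=AM$. Put $a_*=M_{11}$ and $g_*=M_{21}^+$. The $(2,2)$ entry of $M^+A=AM$ gives $M_{12}=-wg_*$. Thus $M$ is the matrix associated with $(a_*,g_*)$, and by \eqref{lax} these Laurent polynomials satisfy the equations \eqref{sys} with $\gamma=0$. They are real on the circle. Since $P'(E)=0$, Lemma \ref{mono} shows that $g_*$ has mean zero and degree at most $(q-1)/2$. The same holds for $a_*$, by the first equation and because $\omega^n\ne-1$ for all $n$.

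Let $a,g$ be the polynomials that vanish at $0$ and have real parts $a_*,g_*$ on the circle. The first equation in \eqref{sys} holds coefficient by coefficient, so it holds for $(a,g)$. The left side of the second equation is a polynomial in $z$, since $g(0)=0$. Its real part vanishes on the circle, so it is an imaginary constant $i\kappa$.

If $\kappa=0$, then \eqref{rec} forces $a=g=0$. This gives $M=0$ and $\det T=P(E)^2/4$, whereas $\det T$ is not constant by \eqref{inv}. So $\kappa\ne0$. Dividing $a$ and $g$ by $\kappa$, we obtain $\gamma=i$ and $\kappa X=M$.

Finally, the imaginary part of \eqref{lax} reads $\partial_EA=K^+A-AK$. When this is inserted in the product rule for $\partial_ET$, the sum telescopes to $KT-TK=\kappa[K,X]$.
\end{proof}

Since $X$ and $K$ are real and traceless, there are real functions $m,\rho,\sigma$ on the circle with
$$X^2=mI,\qquad K^2=\rho I,\qquad XK+KX=2\sigma I .$$

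\begin{Lemma}\label{positive}
On the unit circle we have $m>0$, $\rho>0$, $\sigma^2<m\rho$ and $\Im(a\bar b)\,\Im(a\bar c)>0$.
\end{Lemma}

\begin{proof}
By Lemma \ref{mono}(3) and Lemma \ref{construct}, the real traceless matrix $[K,X]$ has positive determinant. Its square is therefore a negative scalar, and its off-diagonal entries have opposite signs. Now
$$[K,X]^2=4(\sigma^2-m\rho)I,\qquad [K,X]_{12}=2\Im(a\bar b),\qquad [K,X]_{21}=-2\Im(a\bar c).$$
This gives the last two inequalities. The first two follow, since $\kappa^2m=P(E)^2/4-\det T\ge0$ by \eqref{floquet}.
\end{proof}

\begin{Remark}
The inequality $m>0$ says that the $j$-th gap of $J_z$ is open. For odd $q$ this recovers a theorem of van Mouche \cite{vM} and Choi, Elliott and Yui \cite{CEY} on rational frequencies.
\end{Remark}

\subsection{The label as a number of zeros}

\begin{Lemma}\label{zeros}
The polynomial $a$ has exactly $|k|$ zeros in the unit disc, counted with multiplicity.
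\end{Lemma}

\begin{proof}
Fix $p/q$ and $j$, and let $\lambda$ vary in $(0,1)$. By \eqref{rec} the polynomial $a$ depends continuously on $\lambda$, and by Lemma \ref{positive} it has no zeros on the circle. So the number of its zeros in the disc is constant.

Let $(\tilde a,\tilde g)$ be a limit point of $(a,g)/\|g\|_2$ as $\lambda\to0$. For $n\ge1$ its coefficients satisfy \eqref{rec} with $\lambda=0$ and $E=-2\cos(\pi j/q)$. Eliminating $\tilde a$, we find that the coefficient of $z^n$ in $\tilde g$, where $1\le n\le(q-1)/2$, vanishes unless $E^2=2+\omega^n+\omega^{-n}$. This condition means $np\equiv\pm j\pmod q$, that is, $n=|k|$. Also $E\ne0$, since $q$ is odd. Hence $\tilde g$ and $\tilde a$ are nonzero multiples of $z^{|k|}$, and the lemma follows from Rouch\'e's theorem.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

Let $\mu^2$ be the maximum of $m$ on the circle. We show that $\mu\le5\Gamma$, and then that $\|g\|_2\le6\mu^2$.

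\medskip
\noindent\textbf{Step 1: Rouch\'e.} From $\kappa^2m=P(E)^2/4-|1+\lambda^qz^q|^2$ we get
$$m(z)=m(1)+\kappa^{-2}\lambda^q|1-z^q|^2 .$$
As $m(1)>0$ and $|1-z^q|\le2$, it follows that $4m\ge\mu^2|1-z^q|^2$.

Consider the two polynomials $2a\pm i(b+c)$. On the circle,
$$|2a\pm i(b+c)|^2=4|a|^2+|b+c|^2\pm4\big(\Im(a\bar b)+\Im(a\bar c)\big),$$
and the last bracket has a constant sign by Lemma \ref{positive}. Let $F$ be the one of the two with the larger modulus. Then $|4a-F|<|F|$ on the circle, so $F$ has exactly $|k|$ zeros in the disc by Lemma \ref{zeros}. Moreover,
$$|F|^2>4|a|^2+|b+c|^2\ge4\big(X_{11}^2+X_{12}X_{21}\big)=4m\ge\mu^2|1-z^q|^2 .$$

Let $F_0=\sum_{n\le|k|}\hat F_nz^n$. The coefficients of $w$ have sum at most $4$, so $|F_0|\le5\Gamma$ on the circle. Suppose that $\mu>5\Gamma$. Then $|(1-z^q)F_0|<|F|$ on the circle, and so $F-(1-z^q)F_0$ has exactly $|k|$ zeros in the disc. But it vanishes to order at least $|k|+1$ at the origin. Hence $\mu\le5\Gamma$.

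\medskip
\noindent\textbf{Step 2: Parseval.} Let $\Delta=a^2-wgg^-$. This is a polynomial with $\Delta(0)=0$. Since $Y^2=\Delta I$, on the circle we have
$$\Delta=m-\rho+2i\sigma .$$
The mean of $\Delta$ is zero, so $\int\rho=\int m\le\mu^2$. The mean of $\Delta^2$ is also zero, so $\Re\Delta$ and $\Im\Delta$ have the same $L^2$ norm. By Lemma \ref{positive},
$$\|\Delta\|_2^2=8\int\sigma^2\le8\int m\rho\le8\mu^4 .$$
On the other hand, multiplying the second equation in \eqref{sys} by $g$ and using the first gives
$$\Delta^+-\Delta=ig .$$
Therefore $\|g\|_2\le2\|\Delta\|_2\le6\mu^2\le150\,\Gamma^2$. \qed

\section{Opening the Gaps}\label{sec-open}

We now return to irrational frequencies.

\begin{Lemma}\label{gap}
Let $\alpha$ be irrational, $0<\lambda\le1$ and $E\in\R$. If the solution of \eqref{rec} with $\gamma=i$ satisfies $\hat g_n\to0$, then $E\notin\Sigma_{\lambda,\alpha}$.
\end{Lemma}

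\begin{proof}
Choose $L\ge1$ with $|\hat g_L|+|\hat g_{L+1}|\le1/4$, and let $a,g$ now denote the two series truncated after the term $z^L$. The first equation in \eqref{sys} still holds. By \eqref{rec}, the left side of the second equation differs from $i$ by two monomials, whose moduli on the circle add up to at most $1/2$.

Fix $z$ with $|z|=1$, and put $r_n=\Im a(\omega^nz)$ and $s_n=\Im g(\omega^nz)$. Taking imaginary parts, we obtain
$$r_n+r_{n+1}=Es_n,\qquad h_n:=E(r_{n+1}-r_n)+t_n^2s_{n-1}-t_{n+1}^2s_{n+1}\ge\tfrac12 .$$
Define
$$(Bu)_n=(r_{n+1}-r_n)u_n+s_n(t_nu_{n-1}-t_{n+1}u_{n+1}).$$
Then $\|B\|\le C$, with $C$ independent of $z$. Let $u$ be real and finitely supported, and expand $\langle(E-J_z)u,Bu\rangle$. The terms in $u_{n-1}u_{n+1}$ cancel. The coefficient of $t_nu_{n-1}u_n$ is
$$(Es_n-r_{n+1}+r_n)-(Es_{n-1}+r_n-r_{n-1})=2r_n-2r_n=0,$$
and the coefficient of $u_n^2$ is $h_n$. Thus
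$$\tfrac12\|u\|^2\le\langle(E-J_z)u,Bu\rangle\le C\,\|(E-J_z)u\|\,\|u\| .$$
As $J_z$ is real and self-adjoint, $E$ is at distance at least $1/(2C)$ from its spectrum, for every $z$. By Lemma \ref{ids}, $E$ is not in the support of $dN_{\lambda,\alpha}$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}
Replacing $x$ by $x+\frac12$ changes the sign of $\lambda$, and Lemma \ref{ids} exchanges $\lambda$ and $1/\lambda$. So we may assume that $0<\lambda\le1$, and also that $0<\alpha<1$.

Fix $k\ne0$. For each large prime $q$, let $p=\lfloor q\alpha\rfloor$ and $\lambda_q=(1-1/q)\lambda<1$. Let $E^{(q)}$ be the energy in Proposition \ref{key} for the parameters $\lambda_q$, $p/q$ and $k$. By \eqref{floquet}, we can pass to a subsequence along which $E^{(q)}$ converges to some $E$.

Let $(a,g)$ be the solution of \eqref{rec} for $\lambda,\alpha,E$ and $\gamma=i$. Each of its coefficients is the limit of the corresponding coefficient of the polynomials in Proposition \ref{key}, because all of them are given by one rational function, which is continuous at the limit point. In particular the sums $\Gamma$, which have a fixed number of terms, stay bounded as $q\to\infty$. Proposition \ref{key} and Fatou's lemma give $\sum_n|\hat g_n|^2<\infty$. By Lemma \ref{gap}, $E\notin\Sigma_{\lambda,\alpha}$.

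It remains to identify the label. The function $N_{\lambda,\alpha}$ is constant near $E$, so weak continuity (Lemma \ref{ids}) and \eqref{floquet} give
$$N_{\lambda,\alpha}(E)=\lim N_{\lambda_q,p/q}\big(E^{(q)}\big)=\lim\{kp/q\}=\{k\alpha\}.$$
This number lies strictly between $0$ and $1$. Hence $E$ belongs to a bounded component of $\R\setminus\Sigma_{\lambda,\alpha}$, which is an open gap with label $k$. \qed

\end{document}
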